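\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Isomorphism classes of ergodic transformations]{Isomorphism classes of ergodic transformations and completeness results for difference sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Difference hierarchy, completeness, isomorphism class, joining, Bernoulli shift.}
\subjclass[2020]{03E15, 37A05, 37A35}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\Aut{{\mathrm{Aut}}}
\def\Erg{{\mathrm{Erg}}}
\def\Iso{{\mathrm{Iso}}}
\def\lcs{{\mathrm{lcs}}}
\def\eps{\varepsilon}
\newcommand{\bS}[1]{\mathbf\Sigma^0_{#1}}
\newcommand{\bP}[1]{\mathbf\Pi^0_{#1}}
\newcommand{\bD}[1]{\mathcal D_2(\mathbf\Pi^0_{#1})}

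\begin{document}

\begin{abstract}
We determine all the pointclasses for which the isomorphism class of an ergodic transformation can be complete, and we characterize the simplest isomorphism classes in terms of self-joinings. We also show that the $K$-automorphisms which are not Bernoulli form a $\bD3$-complete set.
\end{abstract}

\maketitle

\section{Introduction}

A completeness theorem shows that a given definition of a set cannot be simplified. In ergodic theory, a number of such theorems are known for sets of points. The present work proves them for the isomorphism classes of the transformations themselves.

We write $\bD\alpha$ for the family of differences of two $\bP\alpha$ sets. For a pointclass $\Gamma$, a set $A\in\Gamma$ is \emph{$\Gamma$-complete} if each $\Gamma$ subset of $\{0,1\}^\omega$ is the preimage of $A$ under a continuous map.

Ki and Linton \cite{KL} proved that normality to a fixed base is $\bP3$-complete, and Airey, Jackson, Kwietniak and Mance \cite{AJKM} extended this to generic points in subshifts with specification. Beros \cite{Beros} drew attention to the shortage of natural complete sets for difference classes, and supplied one.

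\begin{theorem}[Beros]
The set of numbers which are normal of order $1$, but not of order $2$, in base $2$ is $\bD3$-complete.
\end{theorem}

Further examples of this kind appear in \cite{JMV}.

Now let $\Aut$ be the Polish group of invertible measure-preserving transformations of $X=[0,1)$, with Lebesgue measure $\mu$ and the weak topology. The isomorphism class $[T]$ of $T\in\Aut$ is its conjugacy class. Like every orbit of a continuous Polish group action, it is Borel. Feldman \cite{F74} showed that the Bernoulli shifts and the $K$-automorphisms also form Borel sets. On the other hand, Foreman, Rudolph and Weiss \cite{FRW} proved that isomorphism of ergodic transformations is not a Borel relation. (See \cite{Foreman} for a survey.) These results do not give the exact complexity of any isomorphism class, nor say which complexities are possible.

For countable structures, the corresponding problem was taken up by D.~Miller \cite{DMiller} and A.~Miller \cite{AMiller}, and its solution was completed in \cite{AGHT}. There are related computations for Banach spaces in \cite{CDKR}.

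\begin{theorem}[Alvir--Greenberg--Harrison-Trainor--Turetsky]\label{Scott}
In the space of structures on $\omega$ for a countable language, each isomorphism class is complete for $\bP\beta$ with $\beta\geq1$, for $\bS\beta$ with $\beta\geq3$ a successor, or for $\bD\beta$ with $\beta\geq1$ a successor. Each of these possibilities occurs.
\end{theorem}

We solve the problem for ergodic transformations. The lowest levels are governed by the following property.

\begin{definition}
An ergodic $T$ has \emph{isolated diagonal} if the diagonal joining $\Delta$ is an isolated point of the space of ergodic self-joinings of $T$. Equivalently, there are a finite partition $P$ and $\delta>0$ such that
\begin{equation}\label{isolated}
\lambda\{(x,y):P(x)\neq P(y)\}\geq\delta
\end{equation}
for every ergodic self-joining $\lambda\neq\Delta$.
\end{definition}

Recall that $T$ is \emph{coalescent} if every factor map from $T$ to itself is invertible.

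\begin{theorem}\label{T1}
Let $T\in\Aut$ be ergodic.
\begin{enumerate}
\item[(a)] If $T$ has isolated diagonal and is coalescent, then $[T]$ is $\bD2$-complete.
\item[(b)] If $T$ has isolated diagonal and is not coalescent, then $[T]$ is $\bS3$-complete.
\item[(c)] If $T$ does not have isolated diagonal, then $[T]$ is not $\bS3$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T2}
The isomorphism class of every ergodic $T\in\Aut$ is complete for one of the following pointclasses, where $\alpha<\omega_1$:
\begin{itemize}
\item $\bP\alpha$, with $\alpha\geq3$;
\item $\bS\alpha$, with $\alpha\geq3$ a successor;
\item $\bD\alpha$, with $\alpha\geq2$ a successor.
\end{itemize}
Each of these pointclasses occurs.
\end{theorem}

In particular, single isomorphism classes provide complete difference sets at every successor level from $2$ on. Raising the list in Theorem~\ref{Scott} by one level would omit $\bS3$, and this class requires a separate construction.

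The classical examples can be located exactly.

\begin{theorem}\label{T3}
If $T$ has rank one, then $[T]$ is $\bP3$-complete when $T$ is rigid, and $\bD2$-complete otherwise.
\end{theorem}

The generic transformation is rigid and of rank one, as is every ergodic transformation with discrete spectrum \cite{dJ}. Thus the class of an irrational rotation is strictly more complicated than that of Chacon's transformation.

Finally, we obtain a counterpart of Beros's theorem for two classical notions of randomness of a transformation. It strengthens Ornstein's theorem \cite{Ornstein} that they differ.

\begin{theorem}\label{T4}
The set of $K$-automorphisms which are not Bernoulli is $\bD3$-complete. The set of $K$-automorphisms, the set of Bernoulli shifts, and the isomorphism class of each Bernoulli shift are $\bP3$-complete.
\end{theorem}

The central argument is the proof of Theorem~\ref{T1}(c). It uses self-joinings close to the diagonal to inject noise into $T$, while remaining inside a prescribed $G_\delta$ set.

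\section{Preliminaries and notation}

We use \cite{Kechris} for descriptive set theory and \cite{Glasner} for standard facts about towers, entropy, joinings and group extensions.

A \emph{system} is an invertible measure-preserving transformation of a standard probability space. Null sets are ignored. The ergodic elements of $\Aut$ form a $G_\delta$ set $\Erg$. A \emph{partition} is a measurable function with finite range, and $d(P,Q)$ is the measure of $\{P\neq Q\}$. Fix a countable $d$-dense family $\mathcal Q$ of $\omega$-valued partitions of $X$. The \emph{process} $(T,P)$ is the law of $(P\circ T^n)_{n\in\ZZ}$. Laws on finite sets are compared in total variation.

If $S$ is a system on a non-atomic space $Y$, let $\Iso(Y)$ be the Polish space of measure isomorphisms $g:Y\to X$. Put $S^g=gSg^{-1}\in\Aut$; this is continuous in $g$. The sets
\[
U(P,Q,\eps)=\{g:d(Q\circ g,P)<\eps\}
\]
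are open, and those with $P=Q\circ g$ form a neighborhood base at $g$. For a conjugacy invariant $\mathcal X\subseteq\Aut$, we write $S\in\mathcal X$ to mean $S^g\in\mathcal X$.

The first lemma follows the arguments given for countable structures in \cite{DMiller,AMiller,AGHT}.

\begin{lemma}\label{orbits}
Let $T\in\Aut$.
\begin{enumerate}
\item[(a)] If $[T]$ is the union of a $\bS\alpha$ set and a $\bP\alpha$ set, then it is $\bS\alpha$ or $\bP\alpha$.
\item[(b)] $[T]$ is complete for some $\bP\alpha$, or for some $\bS\alpha$ or $\bD\alpha$ with $\alpha$ a successor.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A^\triangle$ and $A^*$ be the sets of $S$ with $S^g\in A$ for non-meagerly many, respectively comeagerly many, $g$. These Vaught transforms are invariant, and they preserve $\bS\alpha$ and $\bP\alpha$ respectively. If $[T]=A\cup B$ with $A,B$ Borel, then $[T]=A^\triangle$ or $[T]=B^*$. This gives (a).

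Let $\alpha\geq1$ be least with $[T]\in\mathbf\Delta^0_{\alpha+1}$. By the Hausdorff--Kuratowski theorem, there is a countable increasing transfinite sequence of $\bS\alpha$ sets $A_\eta$ such that $[T]$ is a union of some of the layers $A_\eta\setminus\bigcup_{\zeta<\eta}A_\zeta$. Take the least $\eta$ with $T\in A_\eta^\triangle$. Every member of $A_\eta^\triangle\setminus\bigcup_{\zeta<\eta}A_\zeta^\triangle$, including $T$, has a conjugate in the $\eta$th layer. Hence this set equals $[T]$, and $[T]\in\bD\alpha$.

Suppose $\alpha$ is a limit and $[T]=B\cap\bigcup_nA_n$, with $B\in\bP\alpha$ and the $A_n$ of lower class. Then $[T]=B^*\cap A_n^\triangle$ for some $n$. So $[T]$ is $\bP\alpha$, and the case $B=\Aut$ shows that it is not $\bS\alpha$. If $\alpha$ is a successor, then $[T]\notin\mathbf\Delta^0_\alpha$ by minimality (or, for $\alpha=1$, because $\Aut$ is connected). By (a), in all cases $[T]$ lies in a class $\Gamma$ named in (b), but not in its dual.

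Let $p:\omega^\omega\to\Aut$ be a continuous open surjection. Category quantifiers along the fibers of $p$ preserve $\bS\alpha$ and $\bP\alpha$, by the same induction as for Vaught transforms; this device is due to Saint Raymond \cite{SR}. So $p^{-1}[T]$ is not in the dual of $\Gamma$ either. Wadge's lemma gives completeness.
\end{proof}

\begin{lemma}\label{copy}
Let $S,S'$ be aperiodic systems with $(S,P)=(S',P')$, and let $\mathcal O\subseteq\Aut$ be open. If $S^g\in\mathcal O$ for some $g\in U(P,Q,\eps)$, then $(S')^{g'}\in\mathcal O$ for some $g'\in U(P',Q,\eps)$.
\end{lemma}

\begin{proof}
By the strong Rokhlin lemma, both systems have towers of height $n$ and measure exactly $1-\eta$ whose bases are independent of the names of length $n$. Match the bases by a measure-preserving map which preserves names. Extend it along the levels, and arbitrarily elsewhere, to a measure isomorphism $k$. Then $d(P\circ k,P')\leq\eta$, and $kS'k^{-1}=S$ off a set of measure $\eta+1/n$. Take $g'=gk$, with $\eta$ and $1/n$ small.
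\end{proof}

\begin{lemma}\label{preserve}
Let $\mathcal X\subseteq\Aut$ be invariant and let $S\in\mathcal X$ be aperiodic.
\begin{enumerate}
\item[(a)] If $\mathcal X$ is $\bS2$, then it contains every extension of $S$.
\item[(b)] If $\mathcal X$ is $\bS3$, there are $P$ and $\eps>0$ such that $\mathcal X$ contains every aperiodic factor of $S$ for which some $P'$ with $d(P,P')<\eps$ is measurable.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Baire's theorem, there are a closed $\mathcal F\subseteq\mathcal X$ and a nonempty $U(P,Q,\eps)$ throughout which $S^g\in\mathcal F$. Lemma~\ref{copy}, applied to the complement of $\mathcal F$, shows that the same holds for any extension of $S$.

(b) There are a $G_\delta$ set $\bigcap_m\mathcal O_m\subseteq\mathcal X$ and a set $U=U(P,Q,2\eps)$, with $P$ and $Q$ equally distributed, such that $S^g\in\bigcap_m\mathcal O_m$ for densely many $g\in U$. Let $S'$, acting on $Y'$, be a factor as in the statement. Then $U'=U(P',Q,\eps)\subseteq\Iso(Y')$ is nonempty.

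Consider a neighborhood $U(Q_1\circ g',Q_1,\eps_1)$ of some $g'\in U'$, with $Q_1$ refining $Q$ and $\eps_1$ small. The set with the same parameters for $S$ is nonempty and contained in $U$. By Lemma~\ref{copy}, the neighborhood therefore contains a $g''$ with $(S')^{g''}\in\mathcal O_m$. So this condition is open and dense in $U'$, for each $m$. Baire's theorem gives $S'\in\mathcal X$.
\end{proof}

The next lemma is modeled on the pull-back theorem for countable structures \cite{KMV}, but it gains one level.

\begin{lemma}\label{pullback}
Let $Z$ be Polish and let $T_z$, for $z\in Z$, be aperiodic systems on one space $Y$. Suppose that the process $(T_z,P)$ is a locally constant function of $z$, for a dense set of partitions $P$. If $\beta\geq1$ and $\mathcal X$ is an invariant $\bS{1+\beta}$ set, then $\{z:T_z\in\mathcal X\}$ is $\bS\beta$. The same holds with $\mathbf\Pi$ in place of $\mathbf\Sigma$.
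\end{lemma}

\begin{proof}
Let $U,V$ range over a countable base of nonempty sets $U(P,Q,\eps)$, with $P$ in the dense set. For any Borel $A\subseteq\Aut$, let $Z(A,U)$ be the set of $z$ with $T_z^g\in A$ for non-meagerly many $g\in U$. If $A$ is open, then $Z(A,U)$ is clopen by Lemma~\ref{copy}. Moreover,
\[
Z\Big(\bigcup_n(\Aut\setminus A_n),U\Big)=\bigcup_n\bigcup_{V\subseteq U}\big(Z\setminus Z(A_n,V)\big).
\]
By induction, $Z(A,U)$ is $\bS\beta$ whenever $A$ is $\bS{1+\beta}$. Apply this to $\mathcal X$ or to its complement.
\end{proof}

The couplings of two standard probability spaces form a compact metrizable convex set, under convergence on measurable rectangles.

\begin{lemma}\label{joinings}
Let $E$ be an ergodic system.
\begin{enumerate}
\item[(a)] The set of $S\in\Aut$ having a joining with $E$ in a given closed set of couplings is closed.
\item[(b)] The set of $S\in\Erg$ having an ergodic joining with $E$ in a given open set $\mathcal W$ of couplings is $\bS2$ in $\Erg$.
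\end{enumerate}
\end{lemma}

\begin{proof}
The relation ``$\lambda$ is a joining of $S$ and $E$'' is closed, so (a) follows from compactness.

For (b), recall that the ergodic joinings are the extreme points of the set $J$ of joinings. Let $\ell$ range over a countable uniformly dense set of continuous affine functions on the couplings. We assert that $\mathcal W$ contains an extreme point of $J$ iff, for some $\ell$, the set $J$ meets $\{\ell\geq0\}$ and misses $\{\ell\geq0\}\setminus\mathcal W$. By Milman's theorem, an extreme point in $\mathcal W$ lies outside the closed convex hull of $J\setminus\mathcal W$, and so is separated from it by some $\ell$. Conversely, $\ell$ attains its maximum on $J$ at an extreme point. Now apply (a).
\end{proof}

\section{The proof of Theorem~\ref{T1}}

Fix an ergodic $T\in\Aut$. We first treat the case of isolated diagonal.

\begin{lemma}\label{factor}
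Suppose $P$ and $\delta$ satisfy \eqref{isolated}. Let $S$ be an ergodic system with a partition $Q$. At most one ergodic joining $\lambda$ of $S$ and $T$ satisfies $\lambda\{Q(s)\neq P(x)\}<\delta/4$, and any such joining is the graph of a factor map $\pi_Q:S\to T$.
\end{lemma}

\begin{proof}
Let $\lambda,\lambda'$ be such joinings, possibly equal, with conditional measures $\lambda_s,\lambda'_s$. The self-joining $\int\lambda_s\times\lambda'_s\,ds$ of $T$ gives $\{P(x)\neq P(y)\}$ mass less than $\delta/2$. By \eqref{isolated} and the ergodic decomposition, it gives the diagonal mass greater than $1/2$.

Taking $\lambda'=\lambda$, we see that the invariant set $\{(s,x):\lambda_s\{x\}>1/2\}$ has positive, hence full, $\lambda$-measure. Thus $\lambda$ is a graph. In general, the maps defined by $\lambda$ and $\lambda'$ agree on an invariant set of positive measure, so they coincide.
\end{proof}

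\begin{claim}\label{upper}
If $T$ has isolated diagonal, then $[T]$ is $\bS3$. If $T$ is also coalescent, then $[T]$ is $\bD2$.
\end{claim}

\begin{proof}[Proof of claim]
For $Q\in\mathcal Q$, call a coupling \emph{$Q$-close} if $\lambda\{Q(s)\neq P(x)\}\leq\delta/16$. Let $\mathcal F_Q$ be the set of $S$ having a $Q$-close joining with $T$. Let $\mathcal G_Q$ be the set of $S$ such that every $Q$-close joining satisfies
\[
\|\mathbb E_\lambda(f(s)\mid x)\|_2>\|f\|_2/3
\]
for all $f$ in a fixed countable dense subset of $L^2\setminus\{0\}$. The left side is lower semicontinuous in $\lambda$. So $\mathcal F_Q$ is closed and $\mathcal G_Q$ is $G_\delta$, by Lemma~\ref{joinings}(a).

Let $S\in\Erg\cap\mathcal F_Q$. By the ergodic decomposition and Lemma~\ref{factor}, the map $\pi_Q$ exists, its graph is $Q$-close, and this graph has weight at least $3/4$ in each $Q$-close joining. If $\pi_Q$ is invertible, the displayed norm is therefore at least $(3/4-1/4)\|f\|_2$. If it is not invertible, its graph violates the inequality for some $f$. Thus $S\in\mathcal G_Q$ iff $\pi_Q$ is invertible, and
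\[
[T]=\Erg\cap\bigcup_Q(\mathcal F_Q\cap\mathcal G_Q).
\]
When $T$ is coalescent, we also have $[T]=\Erg\cap\bigcup_Q\mathcal F_Q\cap\bigcap_Q\mathcal G_Q$.
\end{proof}

\begin{claim}\label{lower}
$[T]$ is neither $\bS2$ nor $\bP2$. If $T$ has isolated diagonal and is not coalescent, then $[T]$ is not $\bP3$.
\end{claim}

\begin{proof}[Proof of claim]
The class $[T]$ is dense and meager \cite[\S2]{Global}, so it is not $\bP2$. It omits the extension $T\times\mathrm{id}$, so it is not $\bS2$, by Lemma~\ref{preserve}(a).

For the second statement, let $T_\infty$ be the inverse limit of $T\leftarrow T\leftarrow\cdots$ along a non-invertible factor map. Every partition of $T_\infty$ can be approximated in a proper factor. By Lemma~\ref{factor}, no proper factor of $T$ contains a partition at distance less than $\delta/4$ from $P$. Hence $T_\infty\notin[T]$. If $[T]$ were $\bP3$, Lemma~\ref{preserve}(b) would place a finite stage of the inverse limit in the complement of $[T]$, which is absurd.
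\end{proof}

With Lemma~\ref{orbits}, these claims prove (a) and (b). We turn to (c).

\begin{claim}\label{entropy}
If $h(T)>0$, then $[T]$ is not $\bS3$.
\end{claim}

\begin{proof}[Proof of claim]
Otherwise, take $P$ and $\eps$ from Lemma~\ref{preserve}(b). Refining $P$, we may assume $h(T,P)>0$. Choose a tower of height $n$ and measure $1-\eta$ whose base $B$ is independent of the partition $P^n$ into names of length $n$. Let $P'$ equal $P$ on the tower and be constant elsewhere. For small $\eta<\eps$ we have $h(T,P')>0$, so $P'$ generates an aperiodic factor. However,
\[
h(T,P')\leq H(1_B)+\mu(B)H(P^n)\longrightarrow(1-\eta)h(T,P)<h(T)
\]
as $n\to\infty$. For large $n$, this factor is not isomorphic to $T$.
\end{proof}

Call self-joinings $\rho,\rho'$ \emph{equivalent} if $\rho'=(\mathrm{id}\times T^k)_*\rho$ for some $k$.

\begin{claim}\label{many}
If $T$ does not have isolated diagonal, then each neighborhood of $\Delta$ contains infinitely many pairwise inequivalent ergodic self-joinings.
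\end{claim}

\begin{proof}[Proof of claim]
If not, a sequence of distinct, equivalent joinings converges to $\Delta$. In terms of Markov operators, $T^{k_i}\Phi\to I$ weakly, with the $k_i$ distinct. These operators are contractions, so the convergence is strong. Thus $T^{-k_i}\to\Phi$ strongly and $T^{k_i-k_{i+1}}\to\mathrm{id}$. The closure of the powers of $T$ is therefore a non-discrete Polish group, and each of its identity neighborhoods is uncountable. The graphs of its elements supply the required joinings.
\end{proof}

In particular, a transformation with minimal self-joinings has isolated diagonal, since its ergodic self-joinings form at most two equivalence classes. It is also coalescent, so it falls under (a).

Assume now, for a contradiction, that $h(T)=0$, that the diagonal is not isolated, and that $[T]$ is $\bS3$. By Baire's theorem, after replacing $T$ with a conjugate, there are open sets $\mathcal O_n$ with $\bigcap_{n\geq1}\mathcal O_n\subseteq[T]$, and a set $U=U(P,P,\eps)$, such that
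\begin{equation}\label{dense}
T^g\in\bigcap_n\mathcal O_n\quad\text{for densely many }g\in U.
\end{equation}
We shall find an element of $\bigcap_n\mathcal O_n$ which is not isomorphic to $T$.

\medskip
\noindent{\scshape The construction.}
Choose $\eps_n>0$, for $n\geq0$, with sum less than $\min\{\eps,10^{-3}\}$, and put $e_n=\eps_0+\dots+\eps_n$. For a self-joining $\lambda_n$ with conditional measures $\lambda_{n,x}$, write
\[
\Phi_nF(x)=\int F\,d\lambda_{n,x},\qquad\kappa_n=\int\lambda_{n,x}\times\lambda_{n,x}\,d\mu(x).
\]
Thus $\|\Phi_nF\|_2^2=\int F\otimes F\,d\kappa_n$ for real $F$. We choose $\lambda_n$ so that
\begin{equation}\label{noise}
\lambda_n\{P(x)\neq P(y)\}<\eps_n,\qquad\kappa_n\{(y,y'):(\exists k)\ y'=T^ky\}<\eps_n.
\end{equation}
To do so, average more than $1/\eps_n$ inequivalent ergodic joinings close to $\Delta$, using Claim~\ref{many}. Two different terms $\rho,\rho'$ of the average contribute nothing to the second quantity. Otherwise $(\mathrm{id}\times T^k)_*\rho$ and $\rho'$ would share conditional atoms over a set of positive measure, for some $k$. Being ergodic and not mutually singular, they would be equal.

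Next fix $f:X\to\{\pm1\}$ with $\|\Phi_1f\|_2^2<\eps_1$. Such an $f$ exists: if independent random signs are assigned to the dyadic intervals of length $2^{-r}$, the expectation of $\|\Phi_1f\|_2^2$ tends to $\kappa_1\{y=y'\}$. For $n\geq1$, define open subsets of $U$ by
\[
U_n=\{g:d(P\circ g,P)<e_{n-1}\text{ and }\|\Phi_n(f\circ g)\|_2^2<3e_n\}.
\]
The identity lies in $U_1$. Finally, let $(f_n)_{n\geq1}$ be dense among the $\pm1$-valued functions, and let $\mathcal H_n$ be the set of $S$ such that
\[
\int f(s)f_n(x)\,d\rho<1/2\quad\text{for every joining $\rho$ of $S$ and $T$}.
\]
Each $\mathcal H_n$ is open by Lemma~\ref{joinings}(a). Considering the graph of an isomorphism, we see that $\bigcap_n\mathcal H_n$ misses $[T]$.

\begin{claim}\label{step}
Let $g\in U_n$ and let $\mathcal N$ be an open neighborhood of $T^g$. There is $g'\in U_{n+1}$ with $T^{g'}\in\mathcal N\cap\mathcal H_n$.
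\end{claim}

Granting the claim, \eqref{dense} lets us perturb $g'$ so that also $T^{g'}\in\mathcal O_n$. Starting with $g_1=\mathrm{id}$ and $\mathcal N_1=\Aut$, we obtain $g_n\in U_n$ and open sets $\mathcal N_n\ni T^{g_n}$ with
\[
\overline{\mathcal N_{n+1}}\subseteq\mathcal N_n\cap\mathcal H_n\cap\mathcal O_n,
\]
whose diameters tend to $0$ in a complete metric. Their common point lies in $\bigcap_n\mathcal O_n\setminus[T]$. This is the desired contradiction.

\medskip
\noindent{\scshape Verification.}
Only Claim~\ref{step} remains.

\begin{proof}[Proof of claim]
Put $F=f\circ g$. We take $g'=gu$, where $u\in\Aut$ is to satisfy:
\begin{enumerate}
\item[(i)] $uTu^{-1}\in g^{-1}\mathcal Ng$ and $d(P\circ u,P)<\eps_n$;
\item[(ii)] $\|\Phi_{n+1}(F\circ u)\|_2^2<3e_{n+1}$;
\item[(iii)] $\int(F\circ u)\otimes f_n\,d\rho<1/2$ for every self-joining $\rho$ of $T$.
\end{enumerate}
Choose a partition $R$ refining $P$ and $F$, and $\eta>0$, such that $S\in g^{-1}\mathcal Ng$ whenever the law of $(R,R\circ S)$ is within $2\eta$ of that of $(R,R\circ T)$. By Rokhlin's lemma, divide $X$ measurably into orbit segments of length at most some $L$, whose last points form a set of measure less than $\eta$. Write $x=T^{j(x)}b(x)$, where $b(x)$ is the first point of the segment containing $x$.

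Let $\psi:X\times[0,1]\to X$ be Borel, with $\psi(x,\cdot)$ carrying Lebesgue measure to $\lambda_{n,x}$. Attach independent uniform variables $\xi_I\in[0,1]$ to the dyadic intervals $I$ of length $2^{-r}$. Define a random map by
\[
Y(x)=T^{j(x)}\psi(b(x),\xi_I),\qquad\text{where }b(x)\in I.
\]
Then $Y(x)$ has law $\lambda_{n,x}$, and $Y(Tx)=TY(x)$ unless $x$ is a last point. The restrictions of $Y$ to finitely many given segments are independent once $r$ is large. All limits below are taken as $r\to\infty$, and follow from this independence by dominated convergence.

For bounded Borel $\Psi$, the variable $\int\Psi(x,Y(x))\,d\mu$ has mean $\int\Psi\,d\lambda_n$ and variance tending to $0$. So, in probability, $d(P\circ Y,P)$ tends to a limit smaller than $\eps_n$, and the law of $(R\circ Y,R\circ T\circ Y)$ tends to that of $(R,R\circ T)$. In particular, we can choose $u\in\Aut$, depending on $Y$, with $d(R\circ u,R\circ Y)\to0$ in probability. The pair $(R,R\circ uTu^{-1})$ has the same law as $(R\circ u,R\circ u\circ T)$. Hence (i) holds with probability tending to $1$.

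It now suffices to prove (ii) and (iii), with fixed margins, for $F'=F\circ Y$ in place of $F\circ u$, with probability bounded away from $0$. We have $\mathbb EF'(x)=\Phi_nF(x)$. Points in different orbits lie in different segments, so \eqref{noise} gives
\[
\limsup_r\mathbb E\|\Phi_{n+1}F'\|_2^2\leq\|\Phi_{n+1}\Phi_nF\|_2^2+2\eps_{n+1}<3e_{n+1}-\eps_{n+1}.
\]
By Markov's inequality, there is $c>0$ such that, for all large $r$, we have $\|\Phi_{n+1}F'\|_2^2<3e_{n+1}-\eps_{n+1}/2$ with probability at least $c$.

For (iii), we use $h(T)=0$. Choose $N$ so large that $10\exp(-N/(400L))<c/2$ and that some set $W\subseteq\{\pm1\}^N$ of size at most $\exp(N/(400L))$ contains the $f_n$-names of $9/10$ of the points. Let $D$ be the random set of $x$ such that
\[
\frac1N\sum_{j<N}w_j\,(F'-\Phi_nF)(T^jx)>\frac1{10}\quad\text{for some }w\in W.
\]
For fixed $x,w$ and large $r$, the sum splits into independent centered blocks of at most $L$ terms. Each term ranges in an interval of length $2$. Hoeffding's inequality bounds the probability of the displayed inequality by $\exp(-N/(200L))$. Thus $\limsup_r\mathbb E\mu(D)\leq\exp(-N/(400L))$, and for large $r$ we have $\mu(D)<1/10$ with probability greater than $1-c/2$.

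In that event, averaging over $N$ steps shows that every self-joining $\rho$ satisfies
\[
\int F'\otimes f_n\,d\rho\leq\mu(D)+\frac1{10}+\frac1{10}+\|\Phi_nF\|_1<\frac4{10}.
\]
So (i), (ii) and (iii) hold together with positive probability when $r$ is large.
\end{proof}

This proves Theorem~\ref{T1}.

\section{The proof of Theorem~\ref{T2}}

By Lemma~\ref{orbits} and Claim~\ref{lower}, only the listed classes can occur. Chacon's transformation $C$ has minimal self-joinings \cite{JRS}, so it realizes $\bD2$. We realize $\bS3$ next, and then all the remaining classes.

\subsection*{The class $\bS3$}
By Theorem~\ref{T1}(b), we need an ergodic system with isolated diagonal which is not coalescent.

\medskip
\noindent{\scshape The construction.}
Let $m_n=2^{n+5}$. Let $W_n$ be the set of binary words $v$ with $m_n\leq|v|<2m_n$, carrying the probability $\nu_n(v)=2^{-|v|}/m_n$. Write $v^-$ for $v$ with its last letter deleted.

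Given an automorphism $\tau$ of the rooted binary tree and $c\in\ZZ/m_n$, define $p:W_{n+1}\to W_n$ by letting $p(v)$ be the suffix of $\tau(v)$ whose length lies in $[m_n,2m_n)$ and is congruent to $|v|+c$ modulo $m_n$. This map carries $\nu_{n+1}$ to $\nu_n$ and commutes with changing the last letter. It also satisfies
\begin{equation}\label{parent}
p(v^-)=p(v)^-\quad\text{if }|v|>m_{n+1}\text{ and }|p(v)|>m_n.
\end{equation}

Choose $c$ uniformly, and choose $\tau$ by an independent fair flip at each node. Then $p(v)$ has law $\nu_n$ for each $v$. For $v\neq v'$, the probability that $p(v)=p(v')$ is at most $2^{-m_n}$. Indeed, if $|v|=|v'|$, then $\tau(v)$ and $\tau(v')$ differ at the first place where $v$ and $v'$ differ, and their later letters are independent. If $|v|<|v'|$, equality of the suffixes requires at least $m_n$ letters of $\tau(v')$ to equal letters of $\tau(v)$ of smaller depth. Each requirement has probability $1/2$, given all flips at smaller depths.

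Take $r_n$ independent copies $p_{n,i}$, $i\in\ZZ/r_n$, of this random map. For large $r_n$, the bounded differences inequality and a union bound over $O(r_n)$ events let us fix them so that the following hold.
\begin{enumerate}
\item[(A)] For each $v$, the empirical law of $(p_{n,i}(v))_i$ is within $1/m_n$ of $\nu_n$.
\item[(B)] If $v\neq v'$ or $k\neq0$ in $\ZZ/r_n$, then $p_{n,i}(v)=p_{n,i+k}(v')$ for at most $r_n/m_n$ values of $i$.
\end{enumerate}

Our space consists of the sequences $(i_n,v_n)_{n\geq0}$ with $v_n=p_{n,i_n}(v_{n+1})$. The $i_n$ are independent and uniform. Given all of them, $(v_n)$ is distributed according to the inverse limit of the $\nu_n$. The map $T$ adds $1$ to $(i_n)$, with carry. If the carry stops at $n$, it keeps $v_{n+1},v_{n+2},\dots$ and recomputes $v_n,\dots,v_0$. This is an aperiodic system. The partitions $P_n=(i_0,\dots,i_{n-1},v_n)$ increase and generate. Each orbit splits into \emph{$n$-blocks} of length $r_0\cdots r_{n-1}$, on which $v_n$ is constant.

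\medskip
\noindent{\scshape Verification.}
By (A), the average over any $(n+1)$-block of a $P_n$-measurable function $0\leq f\leq1$ is within $1/m_n$ of $\int f$. Since the $P_n$ increase and generate, $T$ is ergodic.

\begin{claim}
$T$ has isolated diagonal.
\end{claim}

\begin{proof}[Proof of claim]
Along the orbit of a pair $(y,y')$, consider the times at which $P_n$ agrees but $P_{n+1}$ does not. If there are any, the digits $i_0,\dots,i_{n-1}$ agree at all times, and the difference $k$ of the $n$th digits is constant. An $(n+1)$-block of $y$ meets at most two $(n+1)$-blocks of $y'$. By (B), the times in question have upper density at most $2/m_n$. Summing over $n$, we get
\[
\lambda\{P_0(y)=P_0(y')\}\leq\lambda\{y=y'\}+1/8
\]
for every self-joining $\lambda$. An ergodic $\lambda\neq\Delta$ gives the diagonal measure zero, so \eqref{isolated} holds.
\end{proof}

\begin{claim}
$T$ is not coalescent.
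\end{claim}

\begin{proof}[Proof of claim]
By the Borel--Cantelli lemma, almost every $y$ has $|v_n|>m_n$ for all large $n$. By \eqref{parent}, there is a unique point $\phi(y)$ with the same digits $i_n$ and with $n$th word $v_n^-$ for all large $n$. The map $\phi$ commutes with $T$, because $T$ changes only finitely many coordinates. The distance between the laws of $P_n\circ\phi$ and $P_n$ tends to $0$, so $\phi$ preserves measure. Changing the last letter of every $v_n$ defines a measure-preserving involution $\sigma$ without fixed points, and $\phi\sigma=\phi$. So $\phi$ is not invertible.
\end{proof}

\subsection*{The remaining classes}
Each remaining class has the form $\Gamma_{1+\beta}$, where $\Gamma_\beta$ is a class from Theorem~\ref{Scott} with $\beta\geq2$. We code countable structures by ergodic systems so that complexity rises by exactly one level. Building examples from a map with minimal self-joinings is an idea of Rudolph \cite{Rudolph}. For an earlier reduction of graph isomorphism to isomorphism of transformations, see \cite{Foreman}.

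Replacing functions by their graphs identifies a space of structures with a $G_\delta$ set of relational structures, and does not affect the complexities in question. Splitting relations according to equality patterns, we may then regard a structure as a point $M\in\{0,1\}^I$. Here $I$ is the set of pairs $(R,\bar u)$, where $R$ is a relation symbol of arity $k\geq1$ and $\bar u\in\omega^k$ has distinct entries.

We use the following form of the theorem of del Junco, Rahe and Swanson \cite{JRS}. The system $C$ is weakly mixing, and factor maps from an ergodic system to $C$ are jointly independent provided that no two of them differ by a power of $C$.

\medskip
\noindent{\scshape The construction.}
Let $J$ be the set of triples $j=(R,\bar u,\bar n)$ with $(R,\bar u)\in I$, $\bar n\in\ZZ^k$ and $n_1=0$. Put $M(j)=M(R,\bar u)$. Given measurable maps $\varphi_{R,e}:X^k\to\ZZ/2$, for $e\in\{0,1\}$, define
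\[
\psi_{j,e}(x)=\varphi_{R,e}(C^{n_1}x_{u_1},\dots,C^{n_k}x_{u_k}),\qquad x\in X^\omega.
\]
Let $\hat C$ act as $C$ on each coordinate of $X^\omega$. A \emph{coboundary} for a system $S$ is a function $b\circ S-b$, where the \emph{transfer function} $b$ is measurable with values in $\ZZ/2$.

\begin{claim}\label{cocycles}
The $\varphi_{R,e}$ can be chosen so that no nonempty finite sum of the $\psi_{j,e}$, with distinct indices, is a coboundary for $\hat C$.
\end{claim}

\begin{proof}[Proof of claim]
We apply Baire's theorem to the space of all choices, under convergence in measure. Fix the indices of such a sum $\psi$. If $\psi$ is a coboundary, then some $b$ in a fixed countable dense set satisfies
\[
d\Big(\sum_{t<N}\psi\circ\hat C^t,\ b\circ\hat C^N-b\Big)\leq1/4\quad\text{for all }N.
\]
This condition is closed, so it suffices to show that it has empty interior.

Change the finitely many relevant $\varphi_{R,e}$ on each cell of a fine grid, independently with probability $\eta<1/2$. For almost every $x$, the $x_u$ lie in distinct infinite $C$-orbits. So the displayed sum never evaluates the same $\varphi_{R,e}$ twice at one point. As the mesh tends to $0$, the expected distance therefore has lower limit at least $(1-(1-2\eta)^N)/2$, which exceeds $1/3$ for large $N$. For a fine grid, the distance then exceeds $1/4$ with probability at least $1/9$. Meanwhile, each function is changed on a set of measure less than $2\eta$, with probability tending to $1$.
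\end{proof}

Fix such a choice, and define $T_M$ on $X^\omega\times(\ZZ/2)^J$, with the product measure, by
\[
T_M(x,z)=\big(\hat Cx,\ (z_j+\psi_{j,M(j)}(x))_{j\in J}\big).
\]

\medskip
\noindent{\scshape Verification.}
Expand functions in the characters of $(\ZZ/2)^J$. By Claim~\ref{cocycles}, this shows that $T_M$ is ergodic. It also shows that a function of $x$ is a $T_M$-coboundary iff it is $\hat C$-cohomologous to a finite sum of the $\psi_{j,M(j)}$. Hence
\begin{equation}\label{read}
\psi_{j,e}\text{ is a $T_M$-coboundary}\iff e=M(j).
\end{equation}
We shall also use the fact that an ergodic compact group extension has only one invariant measure over the given measure on its base.

\begin{claim}\label{coordinates}
The factor maps $T_M\to C$ are exactly the maps $C^nx_u$.
\end{claim}

\begin{proof}[Proof of claim]
Any other factor map $\pi$ is independent of $x$. The law of $(\pi,x,z)$ is then an invariant measure for $C\times T_M$ over the product measure on $X\times X^\omega$. This group extension is ergodic, since after relabeling it is a factor of some $T_N$. So the law is the product measure, and $\pi$ is independent of $(x,z)$. This is absurd.
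\end{proof}

\begin{claim}\label{decode}
There are a $\bP3$ set $\mathcal C\subseteq\Erg$ and a $\bS2$-measurable map $S\mapsto M_S$ on $\mathcal C$ such that $S\cong T_{M_S}$ for all $S\in\mathcal C$. Moreover, if $S\in\Aut$ is isomorphic to $T_M$, then $S\in\mathcal C$ and $M_S\cong M$.
\end{claim}

\begin{proof}[Proof of claim]
We compute complexities within the $G_\delta$ set $\Erg$. Take $P,\delta$ as in \eqref{isolated} for $C$. Call $Q\in\mathcal Q$ a \emph{code} for $S$ if some joining of $S$ and $C$ has $\lambda\{Q(s)\neq P(x)\}\leq\delta/5$. This is a closed condition on $S$. By Lemma~\ref{factor}, a code determines a factor map $\pi_Q$ with $d(Q,P\circ\pi_Q)\leq\delta/5$. Every factor map has a code.

Distinct factor maps pull $P$ back to partitions at distance at least $\delta$. So, for codes $Q$ and $Q'$,
\[
(\exists n)\ \pi_Q=C^n\pi_{Q'}\iff(\exists n)\ d(Q,Q'\circ S^n)<\delta/2.
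\]
Call such codes equivalent; the right side is an open condition on $S$. Using a fixed enumeration of $\mathcal Q$, let $Q_0,Q_1,\dots$ list the first codes of the equivalence classes, and put $\pi_u=\pi_{Q_u}$. For fixed $u$ and $Q$, the condition $Q_u=Q$ is $\mathbf\Delta^0_2$.

Let $E$ be a factor of some $T_N$ given by finitely many coordinates $x_u$ and $z_j$, including the $x_u$ on which these $z_j$ depend. Consider ergodic joinings $\lambda$ of $S$ and $E$ such that
\begin{enumerate}
\item[($*$)] $\lambda\{Q_u(s)\neq P(x_u)\}<\delta/4$ for each such $u$, and each such $z_j$ agrees with some function of $s$ with probability greater than $1/2$.
\end{enumerate}
Once the $Q_u$ are specified, ($*$) defines an open set of couplings. Under such a joining, $x_u=\pi_u(s)$ by Lemma~\ref{factor}. The law of $(s,z_j)$ is then an ergodic measure for a two-point extension of $S$. So either $z_j$ is a function of $s$, or it is uniform and independent of $s$; the latter contradicts ($*$). Thus $z_j$ is a transfer function for $\psi_{j,N(j)}\circ\pi$, where $\pi=(\pi_u)_u$. Conversely, if these transfer functions exist, then together with the independent maps $\pi_u$ they define a factor map onto $E$, whose graph satisfies ($*$).

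By Lemma~\ref{joinings}(b), the condition ``$\varphi_{R,e}(\pi_{u_1},\dots,\pi_{u_k})$ is an $S$-coboundary'' is therefore $\bS2$. Let $\mathcal C_0$ be the set of $S$ for which all the $Q_u$ exist and, for each $(R,\bar u)$, this condition holds for exactly one $e$. Call that value $M_S(R,\bar u)$. Then $\mathcal C_0$ is $\bP3$, and $S\mapsto M_S$ is $\bS2$-measurable on it.

Let $\mathcal C$ be the set of $S\in\mathcal C_0$ such that every $\psi_{j,M_S(j)}\circ\pi$ is a coboundary, and the transfer functions together with $\pi$ generate the measure algebra. These functions then define an isomorphism $S\to T_{M_S}$.

To compute the complexity of $\mathcal C$, fix a dense sequence $(A_i)$ in the measure algebra of $X$. Also fix increasing finite sets of coordinates, exhausting all coordinates, which define factors $E_m(N)$ of $T_N$ as above. Transfer functions are unique up to a constant. So $S\in\mathcal C_0$ belongs to $\mathcal C$ iff, for each $n$, there are $m\geq n$ and an ergodic joining of $S$ and $E_m(M_S)$ which satisfies ($*$) and under which each of $A_1,\dots,A_n$ is at distance less than $1/n$ from a set of $E_m(M_S)$. The system $E_m(M_S)$ depends on only finitely many bits of $M_S$. By Lemma~\ref{joinings}(b), $\mathcal C$ is $\bP3$.

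Finally, suppose that $S\cong T_M$, and identify the two systems. By Claim~\ref{coordinates}, $\pi_u=C^{k_u}x_{\sigma(u)}$ for integers $k_u$ and a permutation $\sigma$ of $\omega$. The functions $\psi_{j,e}\circ\pi$ are then the $\psi_{j,e}$, reindexed bijectively and composed with powers of $S$. By \eqref{read}, $S\in\mathcal C_0$ and $M_S(R,\bar u)=M(R,\sigma\bar u)$. The transfer functions are the coordinates $z_j$ composed with powers of $S$. Together with $\pi$ they generate, so $S\in\mathcal C$.
\end{proof}

Now choose $M$ whose isomorphism class is $\Gamma_\beta$-complete. Isomorphic structures give isomorphic systems, by permuting coordinates. Claim~\ref{decode} therefore yields
\[
[T_M]=\{S\in\mathcal C:M_S\cong M\},\qquad\{N:T_N\cong T_M\}=\{N:N\cong M\}.
\]
The first identity puts $[T_M]$ in $\Gamma_{1+\beta}$, since this class is closed under intersection with $\bP3$ sets.

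A process of $T_N$ defined by finitely many coordinates depends on only finitely many bits of $N$, so Lemma~\ref{pullback} applies. By the second identity, $[T_M]$ can be $\bS{1+\beta}$ or $\bP{1+\beta}$ only if the class of $M$ is $\bS\beta$ or $\bP\beta$, respectively. By Lemma~\ref{orbits}, $[T_M]$ is $\Gamma_{1+\beta}$-complete. This proves Theorem~\ref{T2}.

\section{The proof of Theorem~\ref{T3}}

Let $T$ have \emph{rank one}: every partition can be approximated by a function of the level in a Rokhlin tower of nearly full measure. Such a $T$ is ergodic and has simple spectrum \cite{Baxter}. Every operator commuting with $T$ is therefore normal. In particular, $T$ is coalescent. Recall that $T$ is \emph{rigid} if its nonzero powers accumulate at the identity.

We need a quantitative form of King's weak closure theorem \cite{King}. Like King, we compare a tower with its translates.

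\begin{lemma}\label{king}
Let $0<\delta\leq1$, and let $\lambda$ be a self-joining of $T$ with $\lambda\{Q(x)\neq P(y)\}<\delta^2$. Then $d(Q,P\circ T^k)<9\delta$ for some $k$. If $\lambda\{x=y\}=0$, we may take $k\neq0$.
\end{lemma}

\begin{proof}
Put $\Phi f=\mathbb E_\lambda(f(y)\mid x)$. The hypothesis gives $\sum_a\|\Phi1_{\{P=a\}}\|_2^2>1-2\delta^2$. By normality, the same holds for $\Phi^*$. Letting $Q'(y)$ be a most likely value of $P(x)$ given $y$, we obtain $\lambda\{P(x)\neq Q'(y)\}<2\delta^2$.

Let $\theta>0$ be very small. Take a tower of height $h$, with level function $\ell$, and words $W,V,V'$ such that, off a set of measure $\theta$, the level is defined and
\[
P=W_\ell,\qquad Q=V_\ell,\qquad Q'=V'_\ell.
\]
If $\lambda\{x=y\}=0$, we can also ensure that $\lambda\{\ell(x)=\ell(y)\}<\theta$, by having the tower approximate a sufficiently fine partition.

Say that a pair of levels $(i,j)$ \emph{matches} if $V_i=W_j$ and $W_i=V'_j$. The non-matching pairs have total $\lambda$-measure less than $3\delta^2$. Call an integer $k$ \emph{good} if at most $\delta h$ pairs with $i-j=k$ fail to match. All pairs with a given difference have the same $\lambda$-measure. Hence the event that $\ell(x)-\ell(y)$ is defined and not good has measure at most $3\delta$.

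Choose a good $k$ of least absolute value; if $\lambda\{x=y\}=0$, make this choice among nonzero integers. Reversing time if necessary, assume $k\geq0$. If both levels are below $k$, then $|\ell(x)-\ell(y)|<k$. So, off a set of measure $3\delta+3\theta$, either $\ell(x)\geq k$ or $\ell(y)\geq k$. In the first case,
\[
P(T^{-k}x)=W_{\ell(x)-k}=V_{\ell(x)}=Q(x)
\]
off a set of measure $\delta+2\theta$. In the second,
\[
P(T^{-k}x)=Q'(T^{-k}y)=V'_{\ell(y)-k}=W_{\ell(y)}=P(y)=Q(x)
\]
off a set of measure $3\delta^2+\delta+2\theta$. The total error is less than $9\delta$.
\end{proof}

Taking $Q=P$, we see that if the diagonal is not isolated, then $T$ is rigid. The converse is immediate. By Theorem~\ref{T1} and Lemma~\ref{orbits}, it remains to show that $[T]$ is $\bP3$.

Ornstein's distance $\bar d((S,Q),(T,P))$ is the least value of $\lambda\{Q(s)\neq P(x)\}$ over all joinings. Let $\mathcal T$ be the set of $S$ such that each process of $S$ is a $\bar d$-limit of processes of $T$, and conversely. It suffices to test partitions in $\mathcal Q$, so $\mathcal T$ is $\bP3$ by Lemma~\ref{joinings}(a).

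\begin{claim}
$\mathcal T=[T]$.
\end{claim}

\begin{proof}[Proof of claim]
Clearly $[T]\subseteq\mathcal T$. Let $S\in\mathcal T$. The first assertion of Lemma~\ref{king} holds for $S$, with $10\delta$ in place of $9\delta$: approximate the joint process of the two partitions by a process of $T$.

Let $S_1,S_2$ be $S,T$ in either order, and let $P_n$ be increasing partitions generating the measure algebra. Choose $Q_n$, with the same alphabet as $P_n$, such that $\bar d((S_1,Q_n),(S_2,P_n))<4^{-n}/2$. For $m\leq n$, let $Q_n^m$ be the coarsening of $Q_n$ corresponding to $P_m$. Composing the $Q_n$ successively with powers of $S_1$, we arrange that $d(Q_n,Q_{n+1}^n)<10\cdot2^{-n}$. For each $m$, the $Q_n^m$ then converge to a partition whose process is $(S_2,P_m)$. These limits are coherent, so they define a factor map $S_1\to S_2$.

The composite $T\to S\to T$ is invertible by coalescence. Hence $S\cong T$.
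\end{proof}

\section{The proof of Theorem~\ref{T4}}

We use these results of Ornstein theory \cite{Ornstein}. Bernoulli shifts are classified by entropy, and they include the mixing finite-state Markov shifts. The Bernoulli property passes to factors, countable products, inverse limits and $\bar d$-limits of processes. The $K$-property passes to factors and countable products \cite{Glasner}.

It follows that $S$ is Bernoulli iff each $(S,Q)$, with $Q\in\mathcal Q$, is a $\bar d$-limit of processes of the Bernoulli shift of infinite entropy. This is a $\bP3$ condition. Since $h(S,Q)$ is upper semicontinuous in $S$, the condition $h(S)\leq a$ is $G_\delta$ and the condition $h(S)\geq a$ is $\bP3$. So the class of each Bernoulli shift is $\bP3$. It is complete by Claim~\ref{entropy} and Lemma~\ref{orbits}.

The $K$-property is also $\bP3$, since it is equivalent to having $\sup_nh(S^n,Q)=H(Q)$ for all $Q\in\mathcal Q$. Indeed, this condition follows from triviality of tails, and it makes each $Q$ independent of the Pinsker algebra.

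For the lower bounds, let $\lcs(w,w')$ be the length of a longest common subsequence of two words. Put
\[
\gamma(R,P)=\sup_n\frac1n\,\mathbb E\,\lcs(w,w'),
\]
where $w,w'$ are independent names of length $n$ for $(R,P)$. The supremum is a limit, by superadditivity. The function $\gamma$ is lower semicontinuous in $R$ and $2$-Lipschitz in $P$. The independent uniform process on $q$ letters has $\gamma\leq3/\sqrt q$, because the probability that $\lcs\geq t$ is at most $\binom nt^2q^{-t}$.

We need three facts about the loosely Bernoulli property \cite{F76,ORW}. Bernoulli shifts have it. It passes to factors and induced maps. If $R$ has it and $h(R)=0$, then $\gamma(R,P)=1$ for every $P$.

Fix a partition $P$ of $X$ into $100$ sets of equal measure. Let $\mathcal B$ be the set of Bernoulli $R\in\Aut$ with $\gamma(R,P)<1/2$. By the estimate above, $\mathcal B$ is nonempty.

\begin{claim}\label{small}
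For each $a>0$, the members of $\mathcal B$ of entropy less than $a$ are dense in $\mathcal B$.
\end{claim}

\begin{proof}[Proof of claim]
Let $R\in\mathcal B$, put $\gamma=\gamma(R,P)$, and let $Q$ refine $P$. For positive integers $s,t$, consider independent $P$-names of lengths $sn$ and $tn$. By Kingman's theorem for the ergodic system $R^s\times R^t$, the ratio $\lcs/n$ tends almost surely to a constant $c(s,t)$. Symmetry and concatenation give
\[
2c(s,t)=c(s,t)+c(t,s)\leq c(s+t,s+t)=(s+t)\gamma.
\]

Fix a small $\eta>0$ and a large $q$. Choose independent $Q$-names $w_1,\dots,w_q$ of length $L+1$. With probability tending to $1$ as $L\to\infty$, the following hold.
\begin{itemize}
\item The empirical law of consecutive pairs in each $w_i$ is within $\eta$ of the law of $(Q,Q\circ R)$.
\item If $i\neq j$, and $v,v'$ are the $P$-names of subintervals of $w_i,w_j$, then
\[
\lcs(v,v')\leq\gamma(|v|+|v'|)/2+\eta L.
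\]
\end{itemize}
For the second point, round the endpoints to a grid whose mesh is a small fixed fraction of $L$, and use stationarity and the bound on $c(s,t)$.

Fix such words and delete the last letter of $w_1$. Concatenate the words independently and uniformly at random. The stationary process so obtained is $(R',Q')$, where $R'$ is the Markov shift recording the current word and position. It is mixing, as the lengths are coprime, and $h(R')\leq(\log q)/L$. Let $P'$ be the coarsening of $Q'$ corresponding to $P$.

Consider a common subsequence of two independent $P'$-names of length $n$. Each name meets at most $m=\lceil n/L\rceil+1$ of the concatenated words. The pairs of word occurrences linked by the subsequence form a chain in the product order, so there are at most $2m$ of them. Different pairs use disjoint subintervals. Hence the pairs with different indices contribute at most $\gamma n+2m\eta L$ letters.

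Among the pairs with equal indices, choose a maximal family in which no occurrence is used twice, and let $t$ be its size. Every pair with equal indices shares an occurrence with this family, so these pairs contribute at most $2t(L+1)$ letters. The family is a common subsequence of the two index sequences, which are independent and uniform after their first terms. So $\mathbb Et\leq(3/\sqrt q+o(1))m$ as $n\to\infty$. For large $L$, we conclude that
\[
\gamma(R',P')\leq\gamma+2\eta+7/\sqrt q.
\]

Change $Q'$ on a set of measure $O(\eta+1/L)$ so that it has the law of $Q$. Then copy $R'$ to $X$ so that this partition becomes $Q$. Taking $Q$ fine, $\eta$ small, and $q$ and then $L$ large, we obtain a member of $\mathcal B$ which is as close to $R$ as we wish and has entropy less than $a$.
\end{proof}

\begin{claim}\label{family}
There is a continuous map $z\mapsto R_z$ from $\{0,1\}^\omega$ to $\Aut$ with the following properties. If $z$ is eventually $0$, then $R_z$ is Bernoulli. Otherwise, $R_z$ is weakly mixing, has entropy zero, and is not loosely Bernoulli.
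\end{claim}

\begin{proof}[Proof of claim]
Weak mixing is a $G_\delta$ condition, as is $h\leq a$. By Claim~\ref{small}, the weakly mixing systems of entropy zero form a dense $G_\delta$ subset $\mathcal G$ of $\overline{\mathcal B}$. We have $\gamma(\cdot,P)\leq1/2$ on $\overline{\mathcal B}$, so no member of $\mathcal G$ is loosely Bernoulli.

An $F_\sigma$ set which misses $\mathcal B$ is meager in $\overline{\mathcal B}$, so it cannot contain $\mathcal G$. By the Kechris--Louveau--Woodin theorem \cite[21.22]{Kechris}, there is a Cantor set contained in $\mathcal B\cup\mathcal G$ which meets $\mathcal B$ in a countable dense subset. Parametrize it by a homeomorphism taking the eventually zero sequences onto that subset.
\end{proof}

Following Feldman \cite{F76}, associate to $R$ the skew product
\[
\tilde R(a,x)=(\sigma a,R^{a_0}x),
\]
where $\sigma$ is the fair Bernoulli shift on $\{0,1\}^\ZZ$. It depends continuously on $R$. By Meilijson's theorem \cite{Meilijson}, $\tilde R$ is a $K$-automorphism whenever $R$ is weakly mixing.

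The map induced by $\tilde R$ on $\{a_0=1\}$ has $R$ as a factor. So $\tilde R$ is not Bernoulli if $R$ is not loosely Bernoulli. On the other hand, suppose that $R$ has an independent generator $Q$, with values in any standard Borel space. The function equal to $Q(x)$ when $a_0=1$, and to a new symbol when $a_0=0$, is then an independent generator for $\tilde R$. So $\tilde R$ is Bernoulli.

Now let $A=\bigcap_mA_m$ and $B=\bigcap_mB_m$ be arbitrary $\bP3$ subsets of $\{0,1\}^\omega$, where the $A_m$ and $B_m$ are $\bS2$. Choose continuous reductions $u_m$ and $v_m$ of $A_m$ and $B_m$ to the $\bS2$-complete set of eventually zero sequences. Using Claim~\ref{family}, put
\[
S_z=\prod_m\big(R_{u_m(z)}\times\tilde R_{v_m(z)}\big),
\]
transferred to $X$ by a fixed measure isomorphism. The map $z\mapsto S_z$ is continuous. The system $S_z$ is a $K$-automorphism iff $z\in A$, and it is Bernoulli iff $z\in A\cap B$. Hence both properties are $\bP3$-complete, and
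\[
z\in A\setminus B\iff S_z\text{ is a $K$-automorphism which is not Bernoulli}.
\]
This proves Theorem~\ref{T4}.

\end{document}
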